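\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\DD}{\mathscr D}
\newcommand{\PP}{\mathscr P}
\newcommand{\Act}{\mathcal A}
\newcommand{\xx}{\mathbf x}
\newcommand{\gopt}{{\rm OptGeo}}

\title{The globalization theorem for the $CD(K,\infty)$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sturm and Villani proved that a non-branching space which satisfies $CD(K,\infty)$ locally satisfies it globally, provided it is locally compact and an additional hypothesis supplies geodesics of finite entropy in advance. We remove both restrictions: every complete, separable, essentially non-branching length space which is locally $CD(K,\infty)$ is $CD(K,\infty)$. This is the infinite-dimensional counterpart of the theorem of Cavalletti and Milman. For branching spaces, where Rajala showed that globalization fails, we prove that it is still enough to test the condition on optimal transports which move every point by a small distance. As an application, the $CD(K,\infty)$ condition lifts to the coverings of an essentially non-branching space, and for $K>0$ all connected coverings are finite.
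\end{abstract}

\tableofcontents

\section{Introduction}

The curvature-dimension condition $CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{StI,StII} involves pairs of probability measures at an arbitrary distance from each other, while the bound on the Ricci tensor which it imitates is a pointwise one. The \emph{globalization problem} asks whether it is enough to check the condition near each point. For $N=\infty$ the condition is the $K$-convexity of the relative entropy along $W_2$-geodesics, and the known answer is the following (the definitions are in \S\ref{ss:cd}).

\begin{theorem}\label{thm:old}
{\rm \cite[Theorem 4.17]{StI}, \cite[Theorem 30.42]{Vi}}
Let $(X,\sfd,\mm)$ be a complete, locally compact, non-branching geodesic space with ${\rm supp}\,\mm=X$, which is locally $CD(K,\infty)$. Then it is $CD(K,\infty)$, provided one of the following holds.
\begin{itemize}
\item[(a)] $X$ is compact and the measures of finite entropy form a geodesic space.
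\item[(b)] $\mm$ is concentrated on a totally convex set of finite-dimensional points.
\end{itemize}
\end{theorem}

The role of (a) and (b) is to provide a geodesic of finite entropy, which can then be improved by local modifications. Assumption (a) is already a weak form of the conclusion. Assumption (b) excludes the infinite-dimensional examples, such as a Hilbert space with a Gaussian measure. Whether one can do without them is left open in \cite[Chapter 30]{Vi}; see also the account in the introduction of \cite{CM}.

Later progress has concerned other cases. For $N<\infty$, Bacher and Sturm \cite{BS} and Erbar, Kuwada and Sturm \cite{EKS} globalized the reduced and the entropic conditions. Cavalletti and Milman \cite{CM} then solved the problem for $CD(K,N)$ in essentially non-branching spaces, and Li \cite{Li} extended their theorem to infinite measures. For locally compact $RCD$ spaces, Ambrosio, Mondino and Savar\'e \cite{AMS} obtained globalization through the Bochner inequality; a recent study of local Riemannian bounds is \cite{ANRV}. In the negative direction, Rajala \cite{Ra16} constructed a branching space which is locally $CD(0,4)$ and satisfies no global curvature-dimension condition.

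Here we settle the case $N=\infty$. We prove in Theorem~\ref{thm:main} that \emph{a complete, separable, essentially non-branching length space which is locally $CD(K,\infty)$ is $CD(K,\infty)$}. To our knowledge this is new even for compact non-branching spaces. We assume neither local compactness nor the existence of geodesics, the measure need only be locally finite, and the non-branching hypothesis is needed only locally. The same theorem contains a statement valid with no hypothesis on branching: \emph{$CD(K,\infty)$ holds as soon as it holds for optimal transports which move every point by a small distance}. Thus the only obstruction in Rajala's example is the passage from small to large supports.

We now describe the method informally. Ambrosio, Gigli, Mondino and Rajala \cite[Section 4]{AGMR}, developing an approach of Sturm and Rajala \cite{Ra12}, construct good geodesics by minimizing the entropy among intermediate measures. They obtain estimates on a minimizer by cutting out a part of the transport, interpolating it anew by means of the $CD$ condition, and putting it back. We cannot minimize among intermediate measures, because all of them might have infinite entropy. We therefore turn the constraint of lying on a geodesic into a penalization and consider, roughly, the functional
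\begin{equation}\label{eq:intro}
n\sum_{i=1}^nW_2^2(\nu_{i-1},\nu_i)+\varepsilon\sum_{i=1}^{n-1}\Ent(\nu_i),
\qquad \nu_0=\mu_0,\quad \nu_n=\mu_1,
\end{equation}
which is finite on many chains of measures. Replacing $\nu_i$ by a midpoint of its two neighbours does not increase the first sum, so at a minimizer it cannot decrease the second. If the $CD$ inequality is available for these neighbours, it follows that $i\mapsto\Ent(\nu_i)$ is convex up to the curvature term. This bound does not depend on $\varepsilon$, and letting $\varepsilon\downarrow0$ produces the missing geodesic.

Two difficulties have to be overcome. First, the neighbours are close only in $W_2$, and an optimal coupling between them may move some mass far away. We handle this by truncating the cost and discarding a small part of the chains. Since $n$ stays fixed, the resulting errors vanish with $\varepsilon$. Second, without local compactness the size of the neighbourhoods where the $CD$ inequality holds need not be bounded below on balls. Here we use completeness to find a point where this size is almost minimal, and show that it can be increased there.

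Some of the ingredients come from other contexts. The convexity in time of the entropy along minimizers of functionals like \eqref{eq:intro} was found in Euclidean domains, by means of the heat flow, by Lavenant \cite{La} and Lavenant--Santambrogio \cite{LS}. Truncated costs are familiar from partial transport \cite{CMc}. The choice of an almost worst point goes back to the globalization theorem for Alexandrov spaces \cite{BGP}.

Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:long} contains the penalization argument, which uses no hypothesis on branching. In Section~\ref{sec:sup} we superpose geodesics in essentially non-branching spaces. The main theorem is stated and proved in Section~\ref{sec:main}. Section~\ref{sec:cons} treats coverings, general branching spaces and finite dimension bounds.

\section{Preliminaries}\label{sec:pre}

This section collects standard facts on optimal transport and entropy, for which we refer to \cite{AGS,Vi}, and introduces the three conditions to be compared.

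In the whole paper $(X,\sfd)$ is a complete and separable length space, and $\mm$ is a Borel measure with full support such that every point has a neighbourhood of finite measure. In particular $\mm$ is inner regular and finite on compact sets. Open balls are denoted by $B(x,r)$, and $K\in\R$ is fixed.

\subsection{Optimal transport}

We write $(\PP_2(X),W_2)$ for the quadratic Wasserstein space. A coupling has \emph{range at most $\delta$} if it is concentrated on $\{\sfd\le\delta\}$. Optimality refers to the cost $\sfd^2$ unless another cost is named. A normalized restriction of an optimal coupling is optimal for the same cost.

Geodesics have constant speed and are defined on $[0,1]$. We denote by $\gopt(\mu_0,\mu_1)$ the set of laws of random geodesics $\gamma$ of $X$ for which $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0$ and $\mu_1$. The laws $\mu_t$ of $\gamma_t$ then form a $W_2$-geodesic, and every $W_2$-geodesic arises in this way \cite{Lis}. Note that a geodesic with endpoints in $B(x,r)$ stays in $B(x,2r)$.

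\subsection{Relative entropy}

Let $\phi(r):=r\log r$. We set $\Ent(\mu):=\int\phi(\rho)\,\d\mm$ if $\mu=\rho\mm$ and $\phi(\rho)^+$ is integrable, and $\Ent(\mu):=+\infty$ otherwise. For a bounded Borel set $A$ of finite measure we put
\[
\DD(A):=\{\mu\in\PP_2(X):\ \mu(A)=1,\ \Ent(\mu)<\infty\}.
\]
On this set $\Ent\ge-\log\mm(A)$, and the sublevels of $\Ent$ in $\DD(A)$ are weakly compact. If $\mu=\sum_ja_j\mu^j$ is a finite convex combination of probability measures concentrated on $A$, the superadditivity and the convexity of $\phi$ give
\begin{equation}\label{eq:mix}
\sum_ja_j\Ent(\mu^j)+\sum_j\phi(a_j)\le\Ent(\mu)\le\sum_ja_j\Ent(\mu^j).
\end{equation}
Terms of weight zero are always omitted. We write $h(p):=-\phi(p)-\phi(1-p)$ for $p\in[0,1]$.

\subsection{Curvature conditions}\label{ss:cd}

We call a $W_2$-geodesic $(\mu_t)$ with endpoints of finite entropy \emph{$K$-convex} if, for all $t\in[0,1]$,
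\begin{equation}\label{eq:cd}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\,\Ent(\mu_1)-\frac K2t(1-t)W_2^2(\mu_0,\mu_1).
\end{equation}

\begin{definition}\label{def:cd}
The space $(X,\sfd,\mm)$ is
\begin{itemize}
\item $CD(K,\infty)$ if any two measures in $\PP_2(X)$ of finite entropy are joined by a $K$-convex geodesic;
\item $CD(K,\infty)$ \emph{at short range} if $\mm$ is finite on bounded sets and for every ball $B$ there is $\delta>0$ such that any two measures in $\DD(B)$ having an optimal coupling of range at most $\delta$ are joined by a $K$-convex geodesic;
\item \emph{locally} $CD(K,\infty)$ if every point has a bounded open neighbourhood $U$ of finite measure such that any two measures in $\DD(U)$ are joined by a $K$-convex geodesic.
\end{itemize}
The geodesics are allowed to leave $B$ and $U$.
\end{definition}

A set of geodesics is \emph{non-branching} if two of its elements which agree on $[0,s]$ for some $s>0$ are equal.

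\begin{definition}\label{def:enb}
The space is \emph{locally essentially non-branching} if every point has an open neighbourhood $U$ with the following property: whenever $\mu_0,\mu_1\in\PP_2(X)$ are absolutely continuous and concentrated on $U$, every element of $\gopt(\mu_0,\mu_1)$ is concentrated on a non-branching Borel set.
\end{definition}

For $U=X$ this is the essential non-branching of Rajala and Sturm \cite{RS}.

\section{From short to long geodesics}\label{sec:long}

In this section we build long $K$-convex geodesics out of short ones. The sets in the statement record where the hypothesis is used, which will matter in Section~\ref{sec:main}.

\begin{theorem}\label{thm:long}
Let $A_0,A_1$ and $\Omega'\subset\Omega$ be bounded Borel sets with $\mm(\Omega)<\infty$, and let $\eta,\delta>0$. Assume that
\begin{itemize}
\item[(a)] $\Omega'$ contains every $z$ such that $\sfd(x,z)+\sfd(z,y)<\sfd(x,y)+\eta$ for some $x\in A_0$, $y\in A_1$;
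\item[(b)] any two measures in $\DD(\Omega')$ having an optimal coupling of range at most $2\delta$ are joined by a $K$-convex geodesic contained in $\DD(\Omega)$.
\end{itemize}
Then any $\mu_0\in\DD(A_0)$ and $\mu_1\in\DD(A_1)$ are joined by a $K$-convex geodesic.
\end{theorem}

We set up the penalized problem in \S\ref{ss:chains}, estimate the entropy of its almost minimizers in \S\ref{ss:repl}, and pass to the limit in \S\ref{ss:lim}.

Fix $\mu_0,\mu_1$ and note that $A_0\cup A_1\subset\Omega'$. Multiplying $\mm$ by a constant, we assume $\mm(\Omega)=1$, so that $\Ent\ge0$ on $\DD(\Omega)$. Put $W:=W_2(\mu_0,\mu_1)$ and $D:=\sup_{A_0\times A_1}\sfd$, and fix once and for all an integer $n\ge2$ with
\begin{equation}\label{eq:n}
n\delta^2\ge D^2+1,\qquad n\delta\ge D.
\end{equation}

\subsection{Chains and the penalized action}\label{ss:chains}

A \emph{chain} is a point $\xx=(x_0,\dots,x_n)\in X^{n+1}$ with $x_0\in A_0$ and $x_n\in A_1$. We define the truncated cost, the action and the excess by
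\[
c(x,y):=\min\{\sfd^2(x,y),\delta^2\},\qquad
\Act(\xx):=n\sum_{j=1}^nc(x_{j-1},x_j),\qquad
e(\xx):=\Act(\xx)-\sfd^2(x_0,x_n).
\]
The choice \eqref{eq:n} ensures that the truncation creates no shortcuts.

\begin{lemma}\label{lem:exc}
Every chain has $e\ge0$, and the following hold.
\begin{itemize}
\item[(1)] If $e(\xx)<1$, then $\sfd(x_{j-1},x_j)<\delta$ and $|\sfd(x_{j-1},x_j)-\sfd(x_0,x_n)/n|\le2\sqrt{e(\xx)}$ for all $j$. If moreover $e(\xx)<\eta^2$, then all the $x_j$ lie in $\Omega'$.
\item[(2)] Let $\Pi^k$ be probability measures on chains whose first and last marginals converge in total variation to $\mu_0$ and $\mu_1$, and suppose $\limsup_k\int\Act\,\d\Pi^k\le W^2$. Then
\[
\int e\,\d\Pi^k\to0,\qquad \int c(x_{j-1},x_j)\,\d\Pi^k\to\frac{W^2}{n^2}\quad\text{for all $j$.}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $d_j:=\sfd(x_{j-1},x_j)$, $L:=\sum_jd_j$ and $\ell:=\sfd(x_0,x_n)\le L$. If some $d_j\ge\delta$, then $\Act\ge n\delta^2$ and so $e\ge1$. Otherwise
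\[
e=n\sum_j(d_j-L/n)^2+(L^2-\ell^2)\ge0.
\]
In this case $|d_j-L/n|\le\sqrt e$ and $L-\ell\le\sqrt e$. Since $\sfd(x_0,x_j)+\sfd(x_j,x_n)\le L$, these bounds and assumption (a) prove (1).

In (2) the end marginals live in a bounded set, so they converge in $W_2$, and $\liminf_k\int\ell^2\,\d\Pi^k\ge W^2$. Hence $\int e\,\d\Pi^k\to0$ and $\int\ell^2\,\d\Pi^k\to W^2$. By (1), the bounded function $c(x_{j-1},x_j)-\ell^2/n^2$ tends to zero in $\Pi^k$-probability, which gives the last assertion.
\end{proof}

Let $\mathscr C$ be the set of probability measures $\Pi$ on $X^{n+1}$ whose marginals $\nu_0,\dots,\nu_n$ satisfy $\nu_0=\mu_0$, $\nu_n=\mu_1$ and $\nu_i\in\DD(\Omega)$ for all $i$.

\begin{lemma}\label{lem:inf}
We have $\inf_{\Pi\in\mathscr C}\int\Act\,\d\Pi=W^2$.
\end{lemma}

\begin{proof}
The inequality $\ge$ follows from $e\ge0$. Let $q$ be an optimal coupling of $\mu_0,\mu_1$ and let $0<\theta<\eta/3$. Choose a compact set $C\subset A_0\times A_1$ with $q(C)>1-\theta$, and split it into finitely many nonempty Borel sets $C_k$ whose projections have diameter less than $\theta$. Pick $(z_0^k,z_n^k)\in C_k$. As $X$ is a length space, there are $z_1^k,\dots,z_{n-1}^k$ with
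\[
\sfd(z_{j-1}^k,z_j^k)\le\bigl(\sfd(z_0^k,z_n^k)+\theta\bigr)/n,\qquad j=1,\dots,n.
\]
The balls $B(z_j^k,\theta)$ lie in $\Omega'$ by (a), so they have finite and positive measure.

Draw $(x_0,x_n)$ with law $q$. If it belongs to $C_k$, draw each $x_j$, $0<j<n$, from the normalized restriction of $\mm$ to $B(z_j^k,\theta)$. If it is not in $C$, put $x_1=\dots=x_{n-1}=x_0$. The law $\Pi$ of this chain belongs to $\mathscr C$ by \eqref{eq:mix}, and
\[
\int\Act\,\d\Pi\le\int\bigl(\sfd+(2n+3)\theta\bigr)^2\,\d q+\theta n\delta^2 .
\]
Now let $\theta\downarrow0$.
\end{proof}

For $\varepsilon>0$ we define on $\mathscr C$
\[
\mathcal F_\varepsilon(\Pi):=\int\Act\,\d\Pi+\varepsilon\sum_{i=1}^{n-1}\Ent(\nu_i),
\]
and we choose $\Pi_\varepsilon\in\mathscr C$ with
\begin{equation}\label{eq:almost}
\mathcal F_\varepsilon(\Pi_\varepsilon)\le\inf_{\mathscr C}\mathcal F_\varepsilon+\varepsilon^2.
\end{equation}
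Since the entropies are nonnegative, Lemma~\ref{lem:inf} gives $\int\Act\,\d\Pi_\varepsilon\to W^2$ as $\varepsilon\downarrow0$. By Lemma~\ref{lem:exc}, the $\Pi_\varepsilon$-measure $p$ of the set of chains having a point outside $\Omega'$ tends to zero. For small $\varepsilon$ we can therefore write
\[
\Pi_\varepsilon=(1-p)\Pi'+p\,\Pi'',
\]
where $\Pi'$ is the normalized restriction of $\Pi_\varepsilon$ to $(\Omega')^{n+1}$. We omit the dependence on $\varepsilon$ and denote by $\nu_i,\nu_i',\nu_i''$ the marginals of $\Pi_\varepsilon,\Pi',\Pi''$. All of them have finite entropy by \eqref{eq:mix}. Put $E_i:=\Ent(\nu_i')$. As $\varepsilon\downarrow0$ we have $\nu_0'\to\mu_0$ and $\nu_n'\to\mu_1$ in total variation and, using \eqref{eq:mix} again,
\begin{equation}\label{eq:ends}
\limsup_{\varepsilon\downarrow0}\int\Act\,\d\Pi'\le W^2,\qquad
\limsup_{\varepsilon\downarrow0}E_0\le\Ent(\mu_0),\qquad
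\limsup_{\varepsilon\downarrow0}E_n\le\Ent(\mu_1).
\end{equation}

\subsection{Entropy bounds for the almost minimizers}\label{ss:repl}

So far we have no uniform bound on $E_1,\dots,E_{n-1}$. It is essential that the error in the next lemma does not involve them.

\begin{lemma}\label{lem:repl}
There are numbers $\omega_\varepsilon\ge0$, tending to zero with $\varepsilon$, such that
\begin{equation}\label{eq:disc}
E_i\le\frac{E_{i-1}+E_{i+1}}2-\frac{KW^2}{2n^2}+\omega_\varepsilon,\qquad 0<i<n.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a new interpolation.} Fix $i$ and set $c_2:=\min\{\sfd^2/2,\delta^2\}$. Then
\begin{equation}\label{eq:c2}
c(x,z)+c(z,y)\ge c_2(x,y)\qquad\text{for all }x,y,z\in X.
\end{equation}
Let $q$ be a $c_2$-optimal coupling of $\nu_{i-1}'$ and $\nu_{i+1}'$. Write $q=(1-s)q^S+s\,q^L$, where $q^S$ and $q^L$ are its normalized restrictions to $\{\sfd^2<2\delta^2\}$ and $\{\sfd^2\ge2\delta^2\}$. Denote by $\alpha_-,\alpha_+$ the marginals of $q^S$ and by $\beta_-,\beta_+$ those of $q^L$. They belong to $\DD(\Omega')$.

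The coupling $q^S$ is optimal for $\sfd^2$ too. Indeed, for any coupling $\hat q$ of $\alpha_-,\alpha_+$,
\[
\frac12\int\sfd^2\,\d\hat q\ge\int c_2\,\d\hat q\ge\int c_2\,\d q^S=\frac12\int\sfd^2\,\d q^S.
\]
By (b), $\alpha_-$ and $\alpha_+$ are joined by a $K$-convex geodesic, with midpoint $\sigma\in\DD(\Omega)$. Lift it to an element of $\gopt(\alpha_-,\alpha_+)$ and let $\tau^S$ be the law of $(\gamma_0,\gamma_{1/2},\gamma_1)$. Let $\tau^L$ be the law of the triple obtained by drawing $(x,y)$ from $q^L$ and then choosing $(x,x,y)$ or $(x,y,y)$ with probability $1/2$ each. The marginals of $\tau:=(1-s)\tau^S+s\,\tau^L$ are $\nu_{i-1}'$, $\tilde\nu$ and $\nu_{i+1}'$, where
\[
\tilde\nu:=(1-s)\sigma+\frac s2(\beta_-+\beta_+)\in\DD(\Omega).
\]
We claim that
\begin{equation}\label{eq:tau}
\int\bigl(c(x,z)+c(z,y)\bigr)\,\d\tau(x,z,y)=\int c_2\,\d q=\frac{1-s}2W_2^2(\alpha_-,\alpha_+)+s\delta^2.
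\end{equation}
The second equality is the optimality of $q^S$. In the first, $\le$ follows from the construction and $c\le\sfd^2$, while $\ge$ follows from \eqref{eq:c2} and the $c_2$-optimality of $q$.

\emph{Step 2: the action.} Glue together, along their common marginals, the law of $(x_0,\dots,x_{i-1})$ under $\Pi'$, the measure $\tau$, and the law of $(x_{i+1},\dots,x_n)$ under $\Pi'$. We obtain a measure $\tilde\Pi$ on chains, with the same marginals as $\Pi'$ except that $\nu_i'$ is replaced by $\tilde\nu$. Only two terms of the action have changed, and by \eqref{eq:c2}
\[
\int c_2\,\d q\le\int c_2(x_{i-1},x_{i+1})\,\d\Pi'\le\int\bigl(c(x_{i-1},x_i)+c(x_i,x_{i+1})\bigr)\,\d\Pi'.
\]
Together with \eqref{eq:tau} this yields
\begin{equation}\label{eq:lower}
\int\Act\,\d\tilde\Pi\le\int\Act\,\d\Pi'.
\end{equation}
Hence Lemma~\ref{lem:exc}(2) applies to $\tilde\Pi$ as $\varepsilon\downarrow0$. The chains coming from $\tau^L$ have a step longer than $\delta$, so their excess is at least $1$. From this and \eqref{eq:tau} we deduce
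\begin{equation}\label{eq:s}
s\le\int e\,\d\tilde\Pi\to0,\qquad W_2(\alpha_-,\alpha_+)\to\frac{2W}n.
\end{equation}

\emph{Step 3: the entropy.} The measure $(1-p)\tilde\Pi+p\,\Pi''$ belongs to $\mathscr C$. By \eqref{eq:lower} its action is not larger than that of $\Pi_\varepsilon$, and only its $i$-th marginal is different. Thus \eqref{eq:almost} and \eqref{eq:mix} give
\[
(1-p)E_i+p\,\Ent(\nu_i'')-h(p)\le\Ent(\nu_i)\le(1-p)\Ent(\tilde\nu)+p\,\Ent(\nu_i'')+\varepsilon.
\]
The entropy of the discarded part cancels, and we are left with
\begin{equation}\label{eq:cmp}
E_i\le\Ent(\tilde\nu)+\frac{\varepsilon+h(p)}{1-p}.
\end{equation}
On the other hand, by \eqref{eq:cd} for $\sigma$ and both inequalities in \eqref{eq:mix},
\begin{align*}
\Ent(\tilde\nu)&\le\frac12\sum_{\pm}\bigl((1-s)\Ent(\alpha_\pm)+s\,\Ent(\beta_\pm)\bigr)-\frac K8(1-s)W_2^2(\alpha_-,\alpha_+)\\
&\le\frac{E_{i-1}+E_{i+1}}2+h(s)-\frac K8(1-s)W_2^2(\alpha_-,\alpha_+).
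\end{align*}
Inserting this into \eqref{eq:cmp} and using \eqref{eq:s} and $p\to0$, we get \eqref{eq:disc}.
\end{proof}

\subsection{Construction of the geodesic}\label{ss:lim}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
By \eqref{eq:disc}, the finite sequence $E_i+\bigl(\frac{KW^2}{2n^2}-\omega_\varepsilon\bigr)i(n-i)$, $0\le i\le n$, is convex. Denoting by $f(t)$ the right hand side of \eqref{eq:cd} and recalling \eqref{eq:ends}, we obtain
\[
\limsup_{\varepsilon\downarrow0}E_i\le f(i/n),\qquad i=0,\dots,n.
\]
So the marginals of $\Pi'$ stay in a weakly compact set, and along a sequence $\varepsilon\downarrow0$ the measures $\Pi'$ converge weakly to some $\bar\Pi\in\mathscr C$. Its marginals satisfy $\Ent(\bar\nu_i)\le f(i/n)$. Since $\Act$ is bounded and continuous, $\int\Act\,\d\bar\Pi\le W^2$.

Lemma~\ref{lem:exc} now shows that $e=0$ almost everywhere and that $(x_0,x_n)$ is an optimal coupling under $\bar\Pi$. It also shows that $\sfd(x_{j-1},x_j)=\sfd(x_0,x_n)/n\le\delta$ and $x_j\in\Omega'$ almost everywhere. Therefore $(x_{j-1},x_j)$ is a coupling of $\bar\nu_{j-1},\bar\nu_j$ of cost $W^2/n^2$ and of range at most $\delta$. All these couplings are optimal, because $\sum_jW_2(\bar\nu_{j-1},\bar\nu_j)\ge W$.

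By (b) we can join each $\bar\nu_{j-1}$ to $\bar\nu_j$ by a $K$-convex geodesic. The concatenation $(\mu_t)$ has constant speed and length $W$, so it is a geodesic from $\mu_0$ to $\mu_1$. Finally, if $t=(i+r)/n$ with $r\in[0,1]$, then
\[
\Ent(\mu_t)\le(1-r)f\Bigl(\frac in\Bigr)+rf\Bigl(\frac{i+1}n\Bigr)-\frac K2r(1-r)\frac{W^2}{n^2}=f(t),
\]
because $f$ is a polynomial with $f''=KW^2$.
\end{proof}

\section{Superposition of geodesics}\label{sec:sup}

In this section we assume that the space is locally essentially non-branching, and we pass from small to large supports. The arguments are variants of known ones, see \cite{StI,RS,EKS}. We give them in full because our hypothesis is only local and balls may have infinite measure.

\begin{lemma}\label{lem:inj}
Let $\pi\in\gopt(\mu_0,\mu_1)$ satisfy $\mu_s\ll\mm$ for all $s\in[0,1]$, and let $t\in(0,1)$. Then there is a Borel map $F$ such that $\gamma=F(\gamma_t)$ for $\pi$-a.e. $\gamma$.
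\end{lemma}

\begin{proof}
Suppose first that $\mu_0,\mu_1$ are concentrated on a set $U$ as in Definition~\ref{def:enb}. Draw $\gamma_t$ from $\mu_t$. Then draw the past $\gamma|_{[0,t]}$ and the future $\gamma|_{[t,1]}$ independently, from their conditional laws under $\pi$. The resulting curve joins $\mu_0$ to $\mu_1$, and the expectation of $\int_0^1|\dot\gamma|^2$ is $W_2^2(\mu_0,\mu_1)$. So its law belongs to $\gopt(\mu_0,\mu_1)$ and is concentrated on a non-branching set. Two conditionally independent futures attached to the same past must therefore coincide almost surely. This means that the conditional law of the future given $\gamma_t$ is a Dirac mass. Reversing time, the same holds for the past.

In general, cover $X$ by countably many such sets $U$. Let $a<b<c$ be times in $[0,1]\cap(\mathbb Q\cup\{t\})$. Restrict $\pi$ to the curves with $\gamma([a,c])\subset U$, and restrict these curves to $[a,c]$. The first case shows that, outside a $\pi$-negligible set, $\gamma_b$ determines $\gamma_c$ among these curves. There are countably many choices of $U,a,b,c$, so we can discard all the exceptional sets.

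Let $\gamma,\gamma'$ be two of the remaining geodesics with $\gamma_t=\gamma_t'$, and let $s_*\ge t$ be the largest time such that they agree on $[t,s_*]$. Suppose $s_*<1$ and choose $U\ni\gamma_{s_*}$. By continuity there are admissible times $a<b<c$, with $t\le b\le s_*<c$, such that both curves map $[a,c]$ into $U$ and $\gamma_c\ne\gamma_c'$. Since $\gamma_b=\gamma_b'$, this is a contradiction. Hence $\gamma=\gamma'$ on $[t,1]$. The interval $[0,t]$ is treated symmetrically. So the conditional laws of $\pi$ given $\gamma_t$ are Dirac masses, as required.
\end{proof}

\begin{definition}
A pair $(x,y)\in X\times X$ is \emph{good} if there are bounded open sets $U\ni x$ and $V\ni y$ of finite measure such that any $\mu_0\in\DD(U)$ and $\mu_1\in\DD(V)$ are joined by a $K$-convex geodesic.
\end{definition}

\begin{proposition}\label{prop:sup}
Let $A$ be a bounded Borel set of finite measure and let $\mu_0,\mu_1\in\DD(A)$. Suppose they have an optimal coupling $q$ of range at most $D$ which is concentrated on good pairs. Then for every $\eta>0$ there is $\pi\in\gopt(\mu_0,\mu_1)$, concentrated on geodesics of length at most $D+2\eta$, such that \eqref{eq:cd} holds at every $t$ for which $\mu_t$ is concentrated on a set of finite measure.
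\end{proposition}

\begin{proof}
Cover the set of good pairs by countably many rectangles $U\times V$ as in the definition, with sides of diameter at most $\eta$. A difference of rectangles is a finite disjoint union of rectangles. Hence $q$ is concentrated on countably many \emph{disjoint} Borel rectangles $R_j$, each contained in some $U\times V$, with $a_j:=q(R_j)>0$.

Join the marginals of $a_j^{-1}q|_{R_j}$ by a $K$-convex geodesic $(\rho_t^j\mm)$, of length $W_j$, and lift it to a plan $\pi_j$. Since $\sum_ja_jW_j^2=W_2^2(\mu_0,\mu_1)$, the plan $\pi:=\sum_ja_j\pi_j$ belongs to $\gopt(\mu_0,\mu_1)$. Under $\pi_j$ we have $(\gamma_0,\gamma_1)\in R_j$, which gives the bound on the lengths. By Lemma~\ref{lem:inj} it also shows that, for $t\in(0,1)$, the measures $\rho_t^j\mm$ are mutually singular.

Let $t\in(0,1)$ be such that $\mu_t$ is concentrated on a set of finite measure, and put $g_s^J:=\sum_{j\le J}a_j\rho_s^j$. Multiply the inequality \eqref{eq:cd} for the $j$-th geodesic by $a_j$, add $\phi(a_j)$ to both sides, and sum over $j\le J$. Mutual singularity at time $t$ and superadditivity of $\phi$ at times $0$ and $1$ give
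\[
\int\phi(g_t^J)\,\d\mm\le(1-t)\int\phi(g_0^J)\,\d\mm+t\int\phi(g_1^J)\,\d\mm-\frac K2t(1-t)\sum_{j\le J}a_jW_j^2.
\]
All three integrals are over fixed sets of finite measure, and $\phi$ is bounded below. We conclude by letting $J\to\infty$, with Fatou's lemma on the left and dominated convergence on the right.
\end{proof}

\section{Equivalence of the local and global formulations of $CD(K,\infty)$}\label{sec:main}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $(X,\sfd)$ be a complete and separable length space, let $\mm$ be a locally finite Borel measure with full support, and let $K\in\R$. Consider the following properties.
\begin{itemize}
\item[(i)] $(X,\sfd,\mm)$ is $CD(K,\infty)$.
\item[(ii)] $(X,\sfd,\mm)$ is $CD(K,\infty)$ at short range.
\item[(iii)] $(X,\sfd,\mm)$ is locally $CD(K,\infty)$.
\end{itemize}
Then (i) and (ii) are equivalent and imply (iii). If the space is locally essentially non-branching, all three are equivalent.
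\end{theorem}

In \S\ref{ss:vol} we reduce (i) to measures with bounded support. In \S\ref{ss:good} we combine the two previous sections with the completeness of $X$.

\subsection{Volume bounds and unbounded supports}\label{ss:vol}

The first lemma is Sturm's volume estimate \cite[Theorem 4.24]{StI}, in a form which uses \eqref{eq:cd} at a single time. We write $\mm_A:=\mm(A)^{-1}\mm|_A$.

\begin{lemma}\label{lem:vol}
Let $0<a<r$ and $\mm(B(o,2a))<\infty$, and let $A\subset B(o,r)$ be a Borel set with $0<\mm(A)<\infty$. Suppose that a geodesic from $\mu_0=\mm_{B(o,a)}$ to $\mu_1=\mm_A$ satisfies \eqref{eq:cd} at $t=a/(2r)$. Then
\[
\log\frac{\mm(A)}{\mm(B(o,a))}\le\frac{2r}a\log\frac{\mm(B(o,2a))}{\mm(B(o,a))}-\frac K2(1-t)W_2^2(\mu_0,\mu_1).
\]
\end{lemma}

\begin{proof}
Geodesics from $B(o,a)$ to $A$ have length less than $2r$. So $\mu_t$ is concentrated on $B(o,2a)$, and $\Ent(\mu_t)\ge-\log\mm(B(o,2a))$. Insert this in \eqref{eq:cd} and divide by $t$.
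\end{proof}

\begin{lemma}\label{lem:unb}
Suppose that $\mm$ is finite on bounded sets and that, for every ball $B$, any two measures in $\DD(B)$ are joined by a $K$-convex geodesic. Then the space is $CD(K,\infty)$.
\end{lemma}

\begin{proof}
Fix $o\in X$ and put $V:=\sfd(o,\cdot)$. Lemma~\ref{lem:vol} gives $\log\mm(B(o,r))\le C(1+r^2)$. So for suitable constants $b,Z>0$ the measure $\tilde\mm:=Z^{-1}\exp(-bV^2)\mm$ is a probability. For $\mu\in\PP_2(X)$ the entropy of $\mu$ relative to $\tilde\mm$ equals $\Ent(\mu)+b\int V^2\,\d\mu+\log Z$. Consequently $\Ent$ is $W_2$-lower semicontinuous and never equal to $-\infty$. Moreover, a family with entropy bounded above and uniformly integrable second moments is relatively compact in $\PP_2(X)$.

Let $\mu_0,\mu_1\in\PP_2(X)$ have finite entropy. Their normalized restrictions $\mu_0^k,\mu_1^k$ to $B(o,k)$ converge to them in $W_2$ and in entropy. Join the restrictions by $K$-convex geodesics $(\mu_t^k)$. We have $\mu_i^k\le2\mu_i$ for $i=0,1$ and large $k$, and $V(\gamma_t)\le2\max\{V(\gamma_0),V(\gamma_1)\}$ along every geodesic $\gamma$. Hence the measures $\mu_t^k$ have uniformly integrable second moments, and their entropies are bounded above by \eqref{eq:cd}. By the Arzel\`a--Ascoli theorem a subsequence converges to a geodesic from $\mu_0$ to $\mu_1$, which is $K$-convex by lower semicontinuity.
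\end{proof}

\subsection{All pairs are good}\label{ss:good}

In this subsection the space is locally $CD(K,\infty)$ and locally essentially non-branching. We first note that, for $o\in X$ and $a,r>0$,
\begin{equation}\label{eq:fin}
\text{all pairs in $B(o,a)\times B(o,r)$ are good}\quad\Longrightarrow\quad\mm(B(o,r))<\infty.
\end{equation}
Indeed, we may decrease $a$ so that $a<r$ and $\mm(B(o,2a))<\infty$. For a compact set $A\subset B(o,r)$ of positive measure, apply Proposition~\ref{prop:sup} to $\mm_{B(o,a)}$ and $\mm_A$. At time $a/(2r)$ the resulting geodesic is concentrated on $B(o,2a)$, so \eqref{eq:cd} holds at that time. Lemma~\ref{lem:vol} then bounds $\mm(A)$ independently of $A$, and \eqref{eq:fin} follows by inner regularity.

\begin{proposition}\label{prop:good}
Every pair in $X\times X$ is good.
\end{proposition}

\begin{proof}
Let $R(z)$ be the supremum of the radii $\rho$ such that all pairs of points of $B(z,\rho)$ are good. It is positive by assumption, and $R(z')\ge R(z)-\sfd(z,z')$. If $R\equiv\infty$ we are done. Suppose instead that $R$ is finite, and hence $1$-Lipschitz.

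There is a point $o$ such that $R>\frac9{10}R(o)$ on $B(o,10R(o))$. Otherwise we could find a sequence with $\sfd(o_k,o_{k+1})<10R(o_k)$ and $R(o_{k+1})\le\frac9{10}R(o_k)$. It would be a Cauchy sequence, and $R$ would vanish at its limit. Write $R(o)=10r$, so that $R>9r$ on $B(o,100r)$.

If $x\in B(o,80r)$ and $\sfd(x,y)<18r$, the length property gives a point $z\in B(o,100r)$ with $x,y\in B(z,9r)$. Thus
\begin{equation}\label{eq:18}
(x,y)\text{ is good whenever }x\in B(o,80r)\text{ and }\sfd(x,y)<18r.
\end{equation}
Combining this with \eqref{eq:fin}, we get $\mm(B(x,17r))<\infty$ for every $x\in B(o,11r)$.

Now fix $x,y\in B(o,11r)$. We apply Theorem~\ref{thm:long} with $\eta=r$, $\delta=r/2$ and
\begin{gather*}
A_0=B(x,r),\qquad A_1=B(y,r),\\
\Omega'=B(x,14r)\cup B(y,14r),\qquad\Omega=B(x,17r)\cup B(y,17r).
\end{gather*}
We have just seen that $\mm(\Omega)<\infty$. Points of $A_0$ and $A_1$ are at distance less than $24r$. So a point $z$ as in assumption (a) is within $13r$ of $A_0\cup A_1$, and belongs to $\Omega'$.

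To check (b), consider an optimal coupling of range at most $r$ between two measures in $\DD(\Omega')$. Since $\Omega'\subset B(o,25r)$, it is concentrated on good pairs by \eqref{eq:18}. Proposition~\ref{prop:sup} provides a plan whose geodesics start in $\Omega'$ and have length at most $3r$. They stay in $\Omega$, so \eqref{eq:cd} holds at all times.

Theorem~\ref{thm:long} shows that $(x,y)$ is good. Hence $R(o)\ge11r$, contradicting $R(o)=10r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume (i). Lemma~\ref{lem:vol}, applied to compact sets $A$, shows that $\mm$ is finite on balls. Then (ii) and (iii) are immediate.

Assume (ii), and let $o\in X$ and $\rho>0$. The hypotheses of Theorem~\ref{thm:long} hold with $\eta=1$, a small $\delta$ and
\begin{equation}\label{eq:balls}
A_0=A_1=B(o,\rho),\qquad\Omega'=B(o,2\rho+1),\qquad\Omega=B(o,4\rho+2).
\end{equation}
So any two measures in $\DD(B(o,\rho))$ are joined by a $K$-convex geodesic, and Lemma~\ref{lem:unb} gives (i).

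Finally, assume (iii) and local essential non-branching. All pairs are good by Proposition~\ref{prop:good}, so $\mm$ is finite on balls by \eqref{eq:fin}. Proposition~\ref{prop:sup} then gives the hypothesis of Lemma~\ref{lem:unb}, and (i) follows. \hfill$\Box$

\section{Consequences and variants}\label{sec:cons}

We give one application of Theorem~\ref{thm:main}, followed by two further uses of the argument of Section~\ref{sec:long} in which branching is allowed.

\subsection{Covering spaces}

Let $\tilde X\to X$ be a covering with $\tilde X$ connected. We give $\tilde X$ the lifted length distance $\tilde\sfd$ (see \cite[Section 3.4]{BBI}) and the lifted measure $\tilde\mm$, so that the projection is locally a measure-preserving isometry. The next statement extends to $N=\infty$ a theorem of Bacher and Sturm \cite{BS}. For weighted manifolds the finiteness assertion is contained in \cite{Wy}.

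\begin{theorem}
Let $(X,\sfd,\mm)$ be locally essentially non-branching. Then it is $CD(K,\infty)$ if and only if $(\tilde X,\tilde\sfd,\tilde\mm)$ is. If this holds with $K>0$, the covering has finitely many sheets. In particular, in this case $\pi_1(X)$ is finite if $X$ is semi-locally simply connected.
\end{theorem}

\begin{proof}
The length space $\tilde X$ is complete, being a covering of a complete length space. It is separable, being a connected and locally separable metric space. Geodesics between points of a ball stay in the doubled ball, so the local properties in Definitions~\ref{def:cd} and~\ref{def:enb} involve only arbitrarily small balls. They therefore hold for $\tilde X$ if and only if they hold for $X$, and Theorem~\ref{thm:main} gives the first claim.

If $K>0$, apply Lemma~\ref{lem:vol} in $\tilde X$ with $a=1$ and $A=B(o,r)\setminus B(o,r-1)$, for $r\ge2$. We get $\tilde\mm(A)\le\exp(Cr-K(r-2)^2/4)$. Hence $\tilde\mm(\tilde X)$ is finite, and it equals $\mm(X)$ times the number of sheets.
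\end{proof}

\subsection{Locally $CD(K,\infty)$ spaces which branch}

In locally compact spaces, the failure of globalization found in \cite{Ra16} amounts on each ball to at most an additive constant in \eqref{eq:cd}. In particular, the requirement on geodesics in Theorem~\ref{thm:old}(a) is satisfied by every compact length space which is locally $CD(K,\infty)$.

\begin{proposition}
Let $X$ be locally compact and locally $CD(K,\infty)$, and let $B$ be a ball. There is $C<\infty$ such that any two measures in $\DD(B)$ are joined by a geodesic which satisfies \eqref{eq:cd} with $C$ added to the right hand side.
\end{proposition}

\begin{proof}
By the Hopf--Rinow theorem closed balls are compact, so they have finite measure. Write $B=B(o,\rho)$ and take the sets \eqref{eq:balls}. Choose $\delta$ such that every ball of radius $4\delta$ centred in $\Omega'$ lies in one of the neighbourhoods $U$ of Definition~\ref{def:cd}. Split $\Omega'$ into $J<\infty$ Borel sets of diameter at most $\delta$.

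An optimal coupling as in Theorem~\ref{thm:long}(b) splits, according to its first coordinate, into at most $J$ pieces. The marginals of each piece are joined by a $K$-convex geodesic. By \eqref{eq:mix}, the superposition of these geodesics satisfies \eqref{eq:cd} up to the error $\log J$. Repeat the proof of Theorem~\ref{thm:long} with this weaker form of (b). The term $\log J$ is added to $\omega_\varepsilon$ in \eqref{eq:disc}, and it appears once more in the final concatenation. This gives the claim with $C=(1+n^2/4)\log J$.
\end{proof}

\subsection{Finite dimension bounds}

Let $N\in[1,\infty)$, $\kappa:=K/N$ and $U_N:=\exp(-\Ent/N)$. Put $\sigma^{(t)}(\theta):=\sin(t\theta\sqrt\kappa)/\sin(\theta\sqrt\kappa)$, read with hyperbolic sines if $\kappa<0$, as $t$ if $\kappa\theta^2=0$, and as $+\infty$ if $\kappa\theta^2\ge\pi^2$. The entropic condition $CD^e(K,N)$ of \cite{EKS} is obtained by replacing \eqref{eq:cd} with
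\begin{equation}\label{eq:cde}
U_N(\mu_t)\ge\sigma^{(1-t)}(W)\,U_N(\mu_0)+\sigma^{(t)}(W)\,U_N(\mu_1),\qquad W=W_2(\mu_0,\mu_1).
\end{equation}
The same replacement defines $CD^e(K,N)$ at short range.

\begin{theorem}
A space which is $CD^e(K,N)$ at short range is $CD^e(K,N)$.
\end{theorem}

\begin{proof}
We follow Section~\ref{sec:long} with the sets \eqref{eq:balls}, taking $\delta$ so small that $4|\kappa|\delta^2<\pi^2$. Recall that for $u,v>0$
\begin{equation}\label{eq:gibbs}
\log(u+v)=\max_{\lambda\in[0,1]}\bigl\{(1-\lambda)\log u+\lambda\log v+h(\lambda)\bigr\}.
\end{equation}
So, for every $\lambda$, the midpoint of $\alpha_-$ and $\alpha_+$ in Lemma~\ref{lem:repl} now has entropy at most
\[
(1-\lambda)\Ent(\alpha_-)+\lambda\Ent(\alpha_+)-Nh(\lambda)-N\log\sigma^{(1/2)}\bigl(W_2(\alpha_-,\alpha_+)\bigr).
\]
In the definition of $\tau^L$ use the probabilities $1-\lambda$ and $\lambda$. The three steps then give, uniformly in $\lambda$,
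\[
E_i\le(1-\lambda)E_{i-1}+\lambda E_{i+1}-Nh(\lambda)+N\log(2\Lambda)+o(1),
\]
where $\Lambda:=\cos(\sqrt\kappa\,W/n)>0$, with a hyperbolic cosine if $\kappa<0$. Along a sequence $\varepsilon\downarrow0$ the numbers $\exp(-E_i/N)\le1$ converge to limits $u_i$. By \eqref{eq:ends} and \eqref{eq:gibbs} they satisfy
\[
u_0\ge U_N(\mu_0),\qquad u_n\ge U_N(\mu_1),\qquad 2\Lambda u_i\ge u_{i-1}+u_{i+1}\quad(0<i<n).
\]
In particular all $u_i$ are positive, so the entropies stay bounded.

Multiplying the last inequalities by $\sin(\pi i/n)$ and summing, we find $\Lambda>\cos(\pi/n)$. Thus $\kappa W^2<\pi^2$. Moreover, the operator $v\mapsto2\Lambda v_i-v_{i-1}-v_{i+1}$ with zero boundary values is positive definite. Its off-diagonal entries are nonpositive, so its inverse preserves positivity. The right hand side $g(t)$ of \eqref{eq:cde} solves the corresponding homogeneous recurrence at the times $i/n$, whence $u_i\ge g(i/n)$. We pass to the limit and concatenate as in \S\ref{ss:lim}. Since $g''=-\kappa W^2g$, the inequalities \eqref{eq:cde} on the $n$ pieces imply \eqref{eq:cde} on $[0,1]$.

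This proves \eqref{eq:cde} for bounded supports. Used in place of \eqref{eq:cd} in Lemma~\ref{lem:vol}, together with $\sigma^{(t)}(\theta)\ge t\exp(-\theta\sqrt{|\kappa|})$, it gives $\log\mm(B(o,r))\le C(1+r)$. The approximation in Lemma~\ref{lem:unb} then applies and completes the proof.
\end{proof}

\end{document}
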